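\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\CC{{\mathbf C}}
\def\PP{{\mathbf P}}
\def\kk{{\mathbf k}}
\def\Un{{\mathbf 1}}
\def\E{{\mathcal E}}
\def\S{{\mathcal S}}
\def\O{{\mathcal O}}
\def\g{{\mathfrak g}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\Aff{{\rm Aff}}
\def\supp{{\rm supp}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\it #1 step.}}

\begin{document}

\title[Relative property (T) in UMD spaces]{Relative property (T) and the spectral gap property with coefficients in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finite dimensional vector space over a local field and $H$ a group acting linearly on $V$. We show that if the pair $(H\ltimes V,V)$ has Kazhdan's property (T), then it has the corresponding property, as well as the fixed point property, for isometric actions on every UMD Banach space. The same holds for the pairs $(\Ga\ltimes\ZZ^d,\ZZ^d)$. In particular, Margulis' graphs on $(\ZZ/n\ZZ)^2$ are expanders with respect to all UMD spaces. We also obtain a spectral gap with coefficients in every UMD space for two classes of actions: affine actions on solenoids which have a scalar spectral gap, and actions of Zariski dense subgroups on finite volume quotients of semisimple Lie groups without compact factors. The main tool is a version of Furstenberg's lemma in which the invariant measure is replaced by a functional calculus on a reflexive Banach space.
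\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a $\sigma$-compact locally compact group, $A$ a closed normal subgroup and $E$ a complex Banach space. By a \emph{representation} of $G$ on $E$ we mean a strongly continuous action by linear isometries. The pair $(G,A)$ has \textbf{property} $(T_E)$ if there are a compact set $Q\subset G$ and a constant $C$ such that
\begin{equation}\label{Eq-T}
\sup_{a\in A}\|\pi(a)\xi-\xi\|\leq C\sup_{g\in Q}\|\pi(g)\xi-\xi\|
\end{equation}
for every representation $\pi$ of $G$ on $E$ and every $\xi\in E$. It has \textbf{property} $(F_E)$ if $A$ fixes a point in every continuous affine isometric action of $G$ on $E$. When $E$ runs over the Hilbert spaces, each of these conditions is equivalent to Kazhdan's relative property (T) (see \cite{BHV}, \cite{Jol}).

The basic examples are the pairs $(SL_2(\kk)\ltimes\kk^2,\kk^2)$, for a local field $\kk$, and $(SL_2(\ZZ)\ltimes\ZZ^2,\ZZ^2)$. The first is the origin of property (T) for higher rank groups, and the second gave the first explicit expanders \cite{Mar}. The classical proofs rest on the spectral theorem for the abelian normal subgroup. Since the work of Bader, Furman, Gelander and Monod \cite{BFGM}, it has been a natural problem to decide for which Banach spaces the rigidity of these pairs persists.

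The available answers proceed by comparison with Hilbert space. They cover $L^p$-spaces \cite{BFGM}, non-commutative $L^p$-spaces \cite{Ol} and, very recently, uniformly bounded representations on Hilbert spaces \cite{DV}. For the associated Poincar\'e inequalities, they also cover uniformly curved spaces (\cite{Pi}, \cite{LS1}) and spaces whose unit ball embeds uniformly in a Hilbert space \cite{Oz}. The theorems of Lafforgue \cite{Laf}, Oppenheim \cite{Op} and de Laat and de la Salle \cite{LS2} apply to all uniformly convex spaces, but they require rank at least two and do not apply to the pairs above.

We solve the problem for UMD spaces. Recall that $E$ is a \textbf{UMD space} if there is a constant $\beta$ such that
$$\Big\|\sum_i\varepsilon_id_i\Big\|_{L^2(E)}\leq\beta\,\Big\|\sum_id_i\Big\|_{L^2(E)}$$
for every finite $E$-valued martingale difference sequence $(d_i)$ and all signs $\varepsilon_i$. The least such $\beta$ is denoted by $\beta(E)$. These are exactly the spaces for which the Hilbert transform is bounded on $L^2(\RR;E)$. No published result reduces them to the classes just listed (compare the question of Rubio de Francia \cite{RdF} on interpolation with Hilbert space). As far as we know, the following theorem is new even for $SL_2(\RR)\ltimes\RR^2$.

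\begin{theorem}\label{Theo-Rel}
Let $V$ be a finite dimensional vector space over a local field $\kk$, and let $H$ be a $\sigma$-compact locally compact group with a continuous linear action on $V$. Set $G=H\ltimes V$. The following are equivalent:
\begin{itemize}
\item[(i)] The pair $(G,V)$ has Kazhdan's property {\rm (T)}.
\item[(ii)] There is no $H$-invariant probability measure on $\PP(V^*)$.
\item[(iii)] For every $\beta$, there are a finite set $Q\subset H$ and a constant $C$ such that \eqref{Eq-T} holds, with $A=V$, for all representations of $G$ on spaces $E$ with $\beta(E)\leq\beta$.
\item[(iv)] The pair $(G,V)$ has $(F_E)$ for every UMD space $E$.
\end{itemize}
\end{theorem}

The equivalence of (i) and (ii) is due to Burger \cite{Bur} and Cornulier \cite[Proposition 3.1.9]{Cor}; see also \cite{CT}. Our contribution is that (ii) implies (iii) and (iv). The result passes to lattices.

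\begin{corollary}\label{Cor-Lattice}
Let $a\geq1$ be an integer, $A=\ZZ[1/a]^d$ and $\Ga$ a subgroup of $GL_d(\ZZ[1/a])$. If $(\Ga\ltimes A,A)$ has property {\rm (T)}, then it has $(T_E)$ and $(F_E)$ for every UMD space $E$. The set $Q$ and the constant $C$ depend on $E$ only through $\beta(E)$.
\end{corollary}

For instance, $SL_2(\ZZ)\ltimes\ZZ^2$ has no proper affine isometric action on a UMD space. This group is generated by the set $\Sigma$ of the four maps sending $(x,y)$ to
$$(x+1,y),\qquad(x,y+1),\qquad(x+y,y),\qquad(x,x+y).$$
Margulis' graphs are the corresponding Schreier graphs on $(\ZZ/n\ZZ)^2$. (They should not be confused with the Cayley graphs of $SL_3(\ZZ/n\ZZ)$ treated in \cite{Op}.) Applying Corollary~\ref{Cor-Lattice} to the representation on $\ell^2((\ZZ/n\ZZ)^2;E)$, we obtain a positive answer, for these graphs and for UMD targets, to the question on vector-valued Poincar\'e inequalities raised in \cite{Pi} and \cite{MN}.

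\begin{corollary}\label{Cor-Margulis}
For every UMD space $E$, there is a constant $C$ such that
$$\frac1{n^2}\sum_{u,v}\|f(u)-f(v)\|^2\leq C\sum_u\sum_{\sigma\in\Sigma}\|f(\sigma u)-f(u)\|^2$$
for all $n\geq1$ and all $f:(\ZZ/n\ZZ)^2\to E$. In particular, Margulis' graphs do not embed coarsely in any UMD space.
\end{corollary}

We turn to measure preserving actions. A representation has \emph{almost invariant vectors} if there are unit vectors $\xi_n$ with $\|\pi(g)\xi_n-\xi_n\|\to0$ uniformly on compact sets. An action on a probability space $X$ has the \textbf{$E$-spectral gap property} if there are no almost invariant vectors in the space $L^2_0(X;E)$ of functions with integral zero. For $E=\CC$, this is the usual spectral gap property.

\begin{theorem}\label{Theo-Sol}
Let $X$ be a solenoid, that is, a compact connected abelian group of finite dimension. Let $\Ga$ be a countable subgroup of the group $\Aff(X)$ of affine transformations of $X$, and let $E\neq\{0\}$ be a UMD space. The following are equivalent:
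\begin{itemize}
\item[(i)] The action of $\Ga$ on $X$ fails the $E$-spectral gap property.
\item[(ii)] The action of $\Ga$ on $X$ fails the spectral gap property.
\item[(iii)] There is a closed connected subgroup $Y\neq X$, invariant under the linear parts of the elements of $\Ga$, such that $\Ga$ has amenable image in $\Aff(X/Y)$.
\end{itemize}
\end{theorem}

The equivalence of (ii) and (iii) is the main theorem of Bekka and Francini \cite{BF}, which extends results of \cite{FS} and \cite{BG} for tori. Our last theorem is a counterpart of Theorem~\ref{Theo-Rel} for non-abelian Lie groups.

\begin{theorem}\label{Theo-Lie}
Let $\Ga$ be a countable group acting by automorphisms on a connected Lie group $G$ with Lie algebra $\g$. Assume that there is no $\Ga$-invariant probability measure on $\PP(\g^*)$. Let $\pi$ be a representation of $\Ga\ltimes G$ on a UMD space. If $\pi|_\Ga$ has almost invariant vectors, then so has $\pi|_G$.
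\end{theorem}

\begin{corollary}\label{Cor-Hom}
Let $G$ be a connected semisimple Lie group without compact factors and $\Lambda$ a lattice in $G$. Let $\Ga$ be a countable subgroup of $G$ such that ${\rm Ad}(\Ga)$ is Zariski dense in ${\rm Ad}(G)$. Then the action of $\Ga$ on $G/\Lambda$ has the $E$-spectral gap property for every UMD space $E$.
\end{corollary}

For unitary representations of semisimple groups, restriction theorems of this kind are due to Shalom \cite{Sh}, who uses the decay of matrix coefficients.

Our proofs adapt the method of \cite{BF}. There, Plancherel's formula turns almost invariant vectors into an invariant mean on the dual group with $0$ removed. The mean is pushed to projective spaces over local fields, Furstenberg's lemma \cite{Fu} is applied at each place, and the places are assembled by a discreteness argument. With Banach coefficients, there is no Plancherel formula and hence no mean. What survives in a UMD space is that smooth functions on the projective space act as Fourier multipliers. The new point is Proposition~\ref{Pro-Calculus}: such a functional calculus, although it has no positivity, still forces the existence of an invariant probability measure. In its proof, the mean ergodic theorem takes the place of Poincar\'e recurrence.

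\begin{remark}
Our results apply to uniformly bounded representations as well, since the invariant norm $\sup_g\|\pi(g)\xi\|$ is again UMD. On the other hand, the boundedness of singular integrals is essential to the method, and we make no claim about arbitrary uniformly convex spaces.
\end{remark}

Section~\ref{S-Prel} contains Proposition~\ref{Pro-Calculus} and the construction of the functional calculus. The results stated above are proved in Section~\ref{S-Proofs}.

\section{Some preliminary results}\label{S-Prel}

\subsection{UMD spaces, transference and ergodic averages}
We use four standard facts. For the first two, see \cite[Chapters 4 and 5]{HNVW}; for the third, see \cite{CW} and \cite{BGM}. The fourth is the mean ergodic theorem.

\begin{itemize}
\item[(U1)] UMD spaces are reflexive. The condition $\beta(E)\leq\beta$ passes to closed subspaces, to the spaces $L^2(\Omega;E)$ and to ultraproducts.
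\item[(U2)] (Mihlin's theorem.) Let $m$ be smooth on $\RR^n\setminus\{0\}$, with $|y|^{|\alpha|}|\partial^\alpha m(y)|\leq M$ for $|\alpha|\leq n$. If $\beta(E)\leq\beta$, then the Fourier multiplier with symbol $m$ has norm at most $c(n,\beta)M$ on $L^2(\RR^n;E)$.
\item[(U3)] (Transference.) Let $\tau$ be a representation of a locally compact abelian group $V$ on $E$, and let $f\in L^1(V)$. Then the norm of $\tau(f)=\int f(v)\tau(v)\,dv$ is at most the norm of convolution by $f$ on $L^2(V;E)$.
\item[(U4)] Let $\tau$ be a representation of an abelian group $V$ on a reflexive space $E$. Then $E=E^V\oplus E_0$, where $E^V$ is the space of invariant vectors and $E_0$ is the closed span of the vectors $\tau(v)\xi-\xi$. The associated projection $P$ onto $E^V$ is contractive, and
$$\|\xi-P\xi\|\leq\sup_{v\in V}\|\tau(v)\xi-\xi\|\leq2\|\xi-P\xi\|.$$
If $V=\ZZ$, then the Ces\`aro means of $(\tau(n))_{n\geq1}$ and of $(\tau(-n))_{n\geq1}$ both converge strongly to $P$.
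\end{itemize}

\subsection{Linear groups and invariant measures}
Let $U$ be a finite dimensional vector space over a local field $\kk$. Eigenvalues are taken in an algebraic closure of $\kk$. For $g\in GL(U)$ and $t>0$, there is a $g$-invariant decomposition
$$U=U^{<t}(g)\oplus U^{\geq t}(g)$$
according to the absolute values of the eigenvalues. Over $\RR$, the next lemma goes back to \cite{CG}.

\begin{lemma}\label{Lem-Distal}
Let $U\neq\{0\}$ and let $H$ be a subgroup of $GL(U)$. Assume that, for each $g\in H$, all the eigenvalues of $g$ have the same absolute value. Then $H$ preserves a probability measure on $\PP(U)$.
\end{lemma}

\begin{proof}
Passing to a subspace, we may assume that $U$ is irreducible. It suffices to show that the image of $H$ in $PGL(U)$ is relatively compact.

Suppose that it is not. Then the closure of the set $\{cg:c\in\kk,\ g\in H\}$ in ${\rm End}(U)$ is a semigroup which contains a non-zero singular element. By continuity of the roots of a polynomial, each element of this semigroup has all its eigenvalues of the same absolute value. Its singular elements therefore form a semigroup $\mathcal N$ of nilpotent operators. By Levitzki's theorem \cite[Chapter 2]{RR}, any such semigroup has a non-zero common kernel. This kernel is a proper subspace, and it is $H$-invariant because $\mathcal NH=\mathcal N$. This contradicts irreducibility.
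\end{proof}

\begin{lemma}\label{Lem-Span}
Let a group $H$ act linearly on $V$, with no invariant probability measure on $\PP(V^*)$. Then the subspaces $V^{<1}(g)$, for $g\in H$, span $V$.
\end{lemma}

\begin{proof}
Their span $V'$ is $H$-invariant. On $V/V'$, neither $g$ nor $g^{-1}$ has an eigenvalue of absolute value less than $1$. So all eigenvalues on $(V/V')^*\subset V^*$ have absolute value $1$, and Lemma~\ref{Lem-Distal} gives $V'=V$.
\end{proof}

We shall also need the following form of Propositions 10 and 11 of \cite{BF}.

\begin{proposition}\label{Pro-BF}
Let a group $H$ act linearly on $U$. There is an $H$-invariant subspace $U(H)$ such that the closure of the image of $H$ in $GL(U(H))$ is amenable, and $H$ preserves no probability measure on $\PP(U/U(H))$.
\end{proposition}

\subsection{Furstenberg's lemma for a functional calculus}
A function is called \emph{smooth} if it is of class $C^\infty$ when $\kk$ is archimedean, and if it is locally constant otherwise. Let a group $H$ act linearly on $U$, and by a representation $\pi$ on a Banach space $\E$. A \textbf{covariant calculus} is a unital algebra homomorphism $\rho$ from $C^\infty(\PP(U))$ to the bounded operators on $\E$ such that
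$$\pi(g)\rho(m)\pi(g)^{-1}=\rho(m\circ g^{-1})\qquad\text{for all }g\in H,\ m\in C^\infty(\PP(U)).$$
No continuity of $\rho$ is required, and $H$ is regarded as a discrete group.

\begin{proposition}\label{Pro-Calculus}
Assume that $\E$ is reflexive, carries a covariant calculus, and contains an $H$-invariant vector $\xi\neq0$. Then $H$ preserves a probability measure on $\PP(U)$.
\end{proposition}

\begin{proof}
The set $I=\{m:\rho(m)\xi=0\}$ is a proper $H$-invariant ideal. Let $Z\subset\PP(U)$ be the set of common zeros of its elements. It is $H$-invariant.

\step{First} The set $Z$ is not empty.

Otherwise, by compactness, finitely many $m_i\in I$ would have no common zero. Then $I$ would contain the invertible function $\sum|m_i|^2$.

\step{Second} For $g\in H$ and $t>0$, we have
$$Z\subset\PP(U^{<t}(g))\cup\PP(U^{\geq t}(g)).$$

Denote these two disjoint compact sets by $P^-$ and $P^+$, and let $x$ lie in neither of them. Choose a smooth function $m$ with $m(x)=1$ whose support is disjoint from $P^-\cup P^+$. Choose a smooth function $m_0$ equal to $1$ near $P^+$ and to $0$ near $P^-$. As $n\to+\infty$, the sets $g^n\supp(m)$ tend uniformly to $P^+$, and the sets $g^{-n}\supp(m)$ tend uniformly to $P^-$. Hence, for large $n$,
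$$m\cdot(m_0\circ g^n)=m\qquad\text{and}\qquad m\cdot(m_0\circ g^{-n})=0.$$
Set $\eta=\rho(m_0)\xi$. Since $\xi$ is invariant, $\pi(g)^n\eta=\rho(m_0\circ g^{-n})\xi$ for every $n\in\ZZ$. So, for large $n$,
$$\rho(m)\pi(g)^{-n}\eta=\rho(m)\xi\qquad\text{and}\qquad\rho(m)\pi(g)^n\eta=0.$$
By (U4), the Ces\`aro means of $(\pi(g)^{-n}\eta)_{n\geq1}$ and of $(\pi(g)^n\eta)_{n\geq1}$ have the same limit. Therefore $\rho(m)\xi=0$, and $x\notin Z$.

\step{Third} There is an $H$-invariant probability measure on $\PP(U)$.

We use Furstenberg's device of finite unions of subspaces. These unions are stable under finite intersections and satisfy the descending chain condition. So there is a smallest one, $U_1\cup\dots\cup U_r$, whose projectivization contains $Z$. We write it without redundancy. The $U_i$ are non-zero and are permuted by $H$, so the stabilizer $H_1$ of $U_1$ has finite index in $H$.

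Let $g\in H_1$ and $t>0$. By the second step and minimality, $U_1$ is contained in $U^{<t}(g)\cup U^{\geq t}(g)$, hence in one of these two subspaces. As $t$ is arbitrary, all the eigenvalues of $g$ on $U_1$ have the same absolute value. By Lemma~\ref{Lem-Distal}, $H_1$ preserves a probability measure on $\PP(U_1)$. Its average over $H/H_1$ is $H$-invariant.
\end{proof}

\subsection{Construction of the calculus}\label{SS-Mult}
Let $V$ be a finite dimensional vector space over $\kk$. Fix a non-trivial additive character $\psi$ of $\kk$, and set
$$\widehat f(y)=\int_Vf(v)\psi(y(v))\,dv\qquad(y\in V^*).$$
Let $\S_0$ be the space of Schwartz functions $f$ on $V$ with $\widehat f\in C_c^\infty(V^*\setminus\{0\})$. We regard functions on $\PP(V^*)$ as functions on $V^*\setminus\{0\}$.

If $\kk$ is archimedean, set $\varpi=1/2$ and call every $\kappa\in C_c^\infty(V^*\setminus\{0\})$ \emph{admissible}. Otherwise, let $\varpi$ be a uniformizer of the ring of integers $\O$, and call $\kappa\in C_c^\infty(V^*\setminus\{0\})$ admissible if it is invariant under $\O^\times$.

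\begin{lemma}\label{Lem-Mihlin}
Let $\kappa$ be admissible and $\beta\geq1$. There is a constant $c(\kappa,\beta)$ with the following property. Let $J\subset\ZZ$ be finite and let $h\in\S_0$ be given by $\widehat h(y)=\sum_{n\in J}\kappa(\varpi^ny)$. Then $\|\tau(h)\|\leq c(\kappa,\beta)$ for every representation $\tau$ of $V$ on a space $E$ with $\beta(E)\leq\beta$.
\end{lemma}

\begin{proof}
By (U3), it suffices to bound convolution by $h$ on $L^2(V;E)$. In the archimedean case, the supports of the summands have bounded overlap. So $\widehat h$ satisfies the estimates in (U2) uniformly in $J$.

In the non-archimedean case, choose an $\O$-lattice $M\subset V^*$ such that $\kappa$ is $M$-periodic and vanishes on $M$. Then $\kappa$ is a finite linear combination of indicator functions of sets $\O^\times y_0+M$ with $y_0\notin M$. Such a set equals $L\setminus L'$, where
$$L=\O y_0+M\qquad\text{and}\qquad L'=\varpi\O y_0+M.$$
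We may thus assume that $\kappa=\Un_L-\Un_{L'}$. Since $\varpi L\subset L'\subset L$, the lattices $\varpi^{-n}L'$ and $\varpi^{-n}L$ form a chain, in which $\varpi^{-n}L'$ and $\varpi^{-n}L$ are consecutive.

The multiplier whose symbol is the indicator function of a lattice is the conditional expectation onto the cosets of its annihilator. So convolution by $h$ is a martingale transform with coefficients $0$ and $1$, on each coset of a sufficiently large compact open subgroup of $V$. Its norm is bounded in terms of $\beta$ alone.
\end{proof}

Fix $\vartheta\in C_c^\infty(V^*)$ equal to $1$ near $0$. In the non-archimedean case, take the indicator function of a lattice. For $n\in\ZZ$, define $u_n\in L^1(V)$ by
$$\widehat u_n(y)=\vartheta(\varpi^ny).$$
The $u_n$ are dilates of $u_0$. They have integral $1$ and the same $L^1$-norm. As $n\to+\infty$, the $u_n$ form an approximate identity, whereas $\|u_{-n}(\cdot-v)-u_{-n}\|_1\to0$ for every $v\in V$. Hence, for every representation $\tau$ of $V$ on a reflexive space $E$,
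\begin{equation}\label{Eq-Limits}
\tau(u_n)\xi\to\xi\qquad\text{and}\qquad\tau(u_{-n})\xi\to0\qquad\text{for all }\xi\in E_0.
\end{equation}
For $g\in GL(V)$, we write $g_*f$ for the density of the image of $f(v)\,dv$ under $g$. Its Fourier transform is $\widehat f\circ g^{-1}$, for the dual action of $g$ on $V^*$.

\begin{proposition}\label{Pro-Construction}
Let a group $H$ act linearly on $V$. Let $\pi$ be a representation of $H\ltimes V$ on a space $E$ with $\beta(E)\leq\beta$ and $E^V=\{0\}$. Then $E$ carries a covariant calculus $\rho$ of $C^\infty(\PP(V^*))$, with $\|\rho(m)\|$ bounded in terms of $m$ and $\beta$ only.
\end{proposition}

\begin{proof}
Set $\tau=\pi|_V$. For $f\in\S_0$ and $m\in C^\infty(\PP(V^*))$, define $f_m\in\S_0$ by $\widehat{f_m}=m\widehat f$. The functions $w_n=u_n-u_{-n}$ belong to $\S_0$. By \eqref{Eq-Limits}, $\tau(w_n)$ tends strongly to the identity. So the vectors $\tau(f)\xi$, for $f\in\S_0$ and $\xi\in E$, span a dense subspace of $E$.

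The function $\kappa(y)=m(y)(\vartheta(\varpi y)-\vartheta(y))$ is admissible, and
$$m(y)\widehat w_n(y)=\sum_{j=-n}^{n-1}\kappa(\varpi^jy).$$
By Lemma~\ref{Lem-Mihlin}, the operators $T_n=\tau((w_n)_m)$ have norm at most $c(\kappa,\beta)$. For $f\in\S_0$, we have $T_n\tau(f)=\tau(f_m)$ when $n$ is large. Hence $T_n$ converges strongly to an operator $\rho(m)$ of norm at most $c(\kappa,\beta)$, which is characterized by
$$\rho(m)\tau(f)=\tau(f_m)\qquad\text{for all }f\in\S_0.$$
This formula shows that $\rho$ is a unital homomorphism. It also gives covariance, because $\pi(g)\tau(f)\pi(g)^{-1}=\tau(g_*f)$.
\end{proof}

\section{Proofs of the main results}\label{S-Proofs}

\subsection{Proof of Theorem~\ref{Theo-Rel}}
Each of (iii) and (iv) implies (i), since Hilbert spaces are UMD. We have recalled that (i) is equivalent to (ii). Assume now that (ii) holds.

\step{First} Property (iii) holds.

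Suppose that it fails for some $\beta$. For each pair $i=(Q,n)$, with $Q\subset H$ finite and $n\geq1$, there is then a representation $\pi_i$ on a space $E_i$ with $\beta(E_i)\leq\beta$, together with a vector $\xi$, for which \eqref{Eq-T} fails with $C=4n$.

The projection $P$ of (U4) commutes with $\pi_i(G)$, because $V$ is normal. Replace $E_i$ by $(E_i)_0$, and $\xi$ by the normalization $\xi_i$ of $\xi-P\xi$. We obtain
$$E_i^V=\{0\},\qquad\|\xi_i\|=1,\qquad\max_{g\in Q}\|\pi_i(g)\xi_i-\xi_i\|\leq1/n.$$
Let $\E$ be the ultraproduct of the $E_i$ along an ultrafilter refining the order filter on the pairs $(Q,n)$. By (U1), it is reflexive, and $(\xi_i)$ is an $H$-invariant unit vector in $\E$. Thanks to the uniform bound in Proposition~\ref{Pro-Construction}, the calculi on the $E_i$ define a covariant calculus on $\E$. Proposition~\ref{Pro-Calculus} now contradicts (ii).

\medskip
To prove (iv), consider a continuous affine isometric action $\xi\mapsto\pi(g)\xi+b(g)$ of $G$ on a UMD space $E$. Set $\tau=\pi|_V$ and fix a norm $|\cdot|$ on $V$.

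\step{Second} We have $\|b(v)\|=O(\log(2+|v|))$ on $V$, and $b(V)\subset E_0$.

By Lemma~\ref{Lem-Span}, $V$ has a basis of vectors $v_i\in V^{<1}(g_i)$ with $g_i\in H$. For $t\in\kk$, the vector $g_i^n(tv_i)$ lies in a fixed compact set for some $n=O(\log(2+|t|))$. The first claim follows, because $\|b(\cdot)\|$ is subadditive on $G$ and bounded on compact sets.

The map $Pb:V\to E^V$ is a homomorphism. So
$$k\,\|Pb(v)\|=\|Pb(kv)\|=O(\log(2+k))$$
for integers $k\geq1$, and $Pb(v)=0$. This proves the second claim.

\medskip
Replacing $b$ by $b-Pb$, we may assume that $E=E_0$. For a Schwartz function $f$ on $V$, set $b(f)=\int f(v)b(v)\,dv$. By the second step, $\|b(u_{-n})\|=O(n)$. Define
$$\phi_N=\frac1N\sum_{n=N+1}^{2N}u_{-n}\qquad\text{and}\qquad\zeta_N=b(\phi_N).$$

\step{Third} The sequence $(\zeta_N)$ is bounded.

Fix $g\in H$. The cocycle identity gives $\pi(g)b(v)=b(gv)+\tau(gv)b(g)-b(g)$, where $gv\in V$ denotes the image of $v$ under $g$. Hence
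$$\pi(g)\zeta_N-\zeta_N=\frac1N\,b(h_N)+O(1),\qquad\text{where }h_N=N(g_*\phi_N-\phi_N).$$
We have $\widehat h_N(y)=\sum_{n=N+1}^{2N}\kappa(\varpi^{-n}y)$ for the admissible function $\kappa=\vartheta\circ g^{-1}-\vartheta$. So $\|\tau(h_N)\|=O(1)$, by Lemma~\ref{Lem-Mihlin}.

For large $N$, the supports of $\widehat h_N$ and $\widehat u_{-3N}$ are disjoint. Using the cocycle identity again, we get
$$0=b(h_N*u_{-3N})=b(h_N)+\tau(h_N)\,b(u_{-3N}).$$
Thus $\|b(h_N)\|=O(N)$, and $\pi(g)\zeta_N-\zeta_N$ is bounded for each $g\in H$. Since $E=E_0$, the first step and (U4) show that $(\zeta_N)$ is bounded.

\step{Fourth} The group $V$ has a fixed point.

For $v,w\in V$, we have $b(v)+\tau(v)b(w)=b(w)+\tau(w)b(v)$. Integrating against $\phi_N(w)$ gives
$$\tau(v)\zeta_N+b(v)-\zeta_N=\tau(\phi_N)b(v),$$
which tends to $0$ by \eqref{Eq-Limits}. So every weak cluster point of $(\zeta_N)$ is fixed by $V$. $\square$

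\subsection{Proof of Corollary~\ref{Cor-Lattice}}
The group $A$ is a cocompact lattice in $V=V_0\times\dots\times V_r$, where $V_0=\RR^d$ and the other factors are the spaces $\QQ_p^d$ for the primes $p$ dividing $a$. Let $D$ be a relatively compact Borel fundamental domain, and normalize Haar measure so that $D$ has measure $1$. Since $V=A+D$, the pair $(\Ga\ltimes V,V)$ has property (T). So have its quotients $(\Ga\ltimes V_i,V_i)$, and Theorem~\ref{Theo-Rel} applies to each of them.

Let $\alpha$ be an affine isometric action of $\Ga\ltimes A$ on $E$. Identify $L^2(D;E)$ with the set of locally square integrable maps $F:V\to E$ such that $F(v+c)=\alpha(-c)F(v)$ for all $c\in A$. The formulas
$$(\widetilde\alpha(w)F)(v)=F(v-w),\qquad(\widetilde\alpha(\ga)F)(v)=\alpha(\ga)F(\ga^{-1}v)$$
define a continuous affine isometric action of $\Ga\ltimes V$ on $L^2(D;E)$, which is linear if $\alpha$ is. For $\xi\in E$, let $F_\xi$ be the map equal to $\xi$ on $D$. For $c\in A$, we have $\|\widetilde\alpha(c)F_\xi-F_\xi\|=\|\alpha(c)\xi-\xi\|$. Therefore
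\begin{equation}\label{Eq-Ind}
\sup_{c\in A}\|\alpha(c)\xi-\xi\|\leq\sum_{i=0}^r\sup_{w\in V_i}\|\widetilde\alpha(w)F_\xi-F_\xi\|.
\end{equation}
By Theorem~\ref{Theo-Rel}(iv), the right-hand side is finite. So the abelian group $A$ has bounded orbits in the reflexive space $E$, and it has a fixed point by the Markov--Kakutani theorem.

Assume now that $\alpha$ is linear. For $\ga\in\Ga$, the set $\ga^{-1}D$ meets only finitely many translates $D+c$. Hence $\|\widetilde\alpha(\ga)F_\xi-F_\xi\|$ is at most the largest displacement of $\xi$ under a finite subset of $\Ga\ltimes A$ depending only on $\ga$. Together with \eqref{Eq-Ind} and Theorem~\ref{Theo-Rel}(iii), this proves \eqref{Eq-T}. $\square$

\subsection{Proof of Theorem~\ref{Theo-Sol}}
It is clear that (ii) implies (i), and (iii) implies (ii) by \cite{BF}. We show that (i) implies (iii), following the plan of \cite{BF} with Theorem~\ref{Theo-Rel} in place of invariant means. Let $(f_n)$ be a sequence of almost invariant unit vectors for the representation $\pi$ of $\Ga$ on $L^2_0(X;E)$.

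The dual group $\widehat X$ embeds in the finite dimensional $\QQ$-vector space $\widehat X\otimes\QQ$, on which $\Ga$ acts through its linear parts. For a subspace $W$ of $\widehat X\otimes\QQ$, let $Y_W\subset X$ be the annihilator of $\widehat X\cap W$. It is connected, because $\widehat X/(\widehat X\cap W)$ is torsion free. Let $P_W$ be the contraction of $L^2(X;E)$ given by averaging over $Y_W$. Then
$$P_WP_{W'}=P_{W\cap W'}\qquad\text{and}\qquad\pi(\ga)P_W\pi(\ga)^{-1}=P_{\ga W}.$$
Hence there is a smallest subspace $W$ with $\|P_Wf_n-f_n\|\to0$, and it is $\Ga$-invariant. It is non-zero, since the $f_n$ have integral zero. Set $Y=Y_W$; then $Y\neq X$.

\step{First} Let $p$ be a prime or $\infty$, with $\QQ_\infty=\RR$, and set $W_p=W\otimes\QQ_p$. The closure of the image of $\Ga$ in $GL(W_p)$ is amenable.

Let $W_p(\Ga)$ be as in Proposition~\ref{Pro-BF}. Set $U=W_p/W_p(\Ga)$ and $V=U^*$, and let $j:\widehat X\cap W\to U$ be the natural map. The dual group of $X/Y$ is $\widehat X\cap W$. So the formula
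$$\chi(\iota(v))=\psi\big(v(j\chi)\big)\qquad(\chi\in\widehat X\cap W,\ v\in V)$$
defines a continuous homomorphism $\iota:V\to X/Y$, which is equivariant for the linear parts of $\Ga$. The annihilator of $\iota(V)$ is $\ker j=\widehat X\cap W'$, where $W'=W\cap W_p(\Ga)$.

The action of $\Ga$ and the translations by $\iota(V)$ define a representation of $\Ga\ltimes V$ on the UMD space $L^2(X/Y;E)$. The vectors $P_Wf_n$ are almost invariant under $\Ga$, and $\Ga$ preserves no probability measure on $\PP(V^*)=\PP(U)$. By Theorem~\ref{Theo-Rel}(iii), these vectors are almost invariant uniformly over $\iota(V)$, hence uniformly over its closure $Y_{W'}/Y$. Averaging over this closure gives $\|P_{W'}f_n-f_n\|\to0$. By minimality, $W'=W$, and so $W_p(\Ga)=W_p$.

\step{Second} The image of $\Ga$ in $\Aff(X/Y)$ is amenable.

Let $\Delta$ be a finitely generated subgroup of the image of $\Ga$ in $GL(W)$. In a basis of $W$, the entries of its elements lie in $\ZZ[1/a]$ for some $a\geq1$. So $\Delta$ is discrete in the product of the groups $GL(W_p)$ over $p=\infty$ and the primes $p$ dividing $a$. By the first step, it is contained in a closed amenable subgroup of this product, and is therefore amenable.

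Thus the image of $\Ga$ in $GL(W)$ is amenable. The image of $\Ga$ in $\Aff(X/Y)$ maps onto it with a kernel consisting of translations, so it is amenable too. $\square$

\subsection{Proof of Theorem~\ref{Theo-Lie}}
We replace Fourier multipliers by pseudodifferential operators. For a use of such operators to prove scalar spectral gaps, see \cite{DD}.

For $j=0,-1$, let $\Psi^j$ be the space of compactly supported distributions $K$ on $G$ such that $\phi\mapsto K*\phi$ is a classical pseudodifferential operator of order at most $j$. This operator commutes with right translations. So, for $K\in\Psi^0$, its principal symbol is determined by a smooth function $\sigma(K)$ on $\g^*\setminus\{0\}$, homogeneous of degree $0$. The standard calculus \cite[Sections 18.1 and 18.2]{Ho} gives the following facts.
\begin{itemize}
\item $\Psi^0$ is an algebra under convolution, and $\sigma$ is a unital homomorphism with kernel $\Psi^{-1}$. Moreover, $\Psi^{-1}\subset L^1(G)$.
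\item Every $m\in C^\infty(\PP(\g^*))$ is of the form $\sigma(K)$. Indeed, cut off the inverse Fourier transform of $m$ near $0\in\g$, and transport it to $G$ by the exponential map.
\item For $\ga\in\Ga$ and $K\in\Psi^0$, we have $\ga_*K\in\Psi^0$ and $\sigma(\ga_*K)=\sigma(K)\circ\ga^{-1}$.
\end{itemize}
Let $E$ be the space of $\pi$. On the dense span of the vectors $\pi(f)\xi$, for $f\in C_c^\infty(G)$ and $\xi\in E$, define $\pi(K)\eta=\langle K,\,g\mapsto\pi(g)\eta\rangle$. Then $\pi(K)\pi(f)=\pi(K*f)$.

\step{First} For $K\in\Psi^0$, the operator $\pi(K)$ is bounded on $E$.

A properly supported classical operator of order $0$ is locally bounded on $E$-valued $L^2$-functions. To see this, work in a chart. Operators of negative order are handled by Schur's test. So we may assume that the symbol $a(x,y)$ is compactly supported in $x$ and homogeneous of degree $0$ for large $y$. Expanding $a$ in a Fourier series in $x$, we write the operator as a sum of products of a multiplication operator by a Fourier multiplier. The multiplication operators are uniformly bounded, and the Mihlin constants of the multipliers decrease rapidly. So (U2) applies.

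Now let $\eta$ belong to the dense span above, and set $F(x)=\pi(x^{-1})\eta$ for $x\in G$. Then
$$(K*F)(x)=\pi(x^{-1})\pi(K)\eta.$$
The functions $F$ and $K*F$ have constant norms $\|\eta\|$ and $\|\pi(K)\eta\|$. Integrating over a compact neighbourhood of the identity and using local boundedness, we get $\|\pi(K)\eta\|\leq C_K\|\eta\|$.

\medskip
Let $(\xi_n)$ be almost invariant unit vectors for $\Ga$. They define a $\Ga$-invariant unit vector $\xi$ in an ultrapower $\E$ of $E$, on which every bounded operator on $E$ acts. Let $\E_c$ be the closed span of the subspaces $\pi(f)\E$ for $f\in C_c^\infty(G)$. It is invariant under $\pi(\Ga\ltimes G)$ and $\pi(\Psi^0)$, and it contains $\pi(f)\E$ for every $f\in L^1(G)$. The action of $G$ on $\E_c$ is strongly continuous.

\step{Second} The vector $\xi$ belongs to $\E_c$.

Since $\Psi^{-1}\subset L^1(G)$, the operator induced by $\pi(K)$ on $\E/\E_c$ depends only on $\sigma(K)$. The three facts above show that these operators form a covariant calculus of $C^\infty(\PP(\g^*))$ on the reflexive space $\E/\E_c$. By Proposition~\ref{Pro-Calculus}, the image of $\xi$ in $\E/\E_c$ is zero.

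\step{Third} The vector $\xi$ is $G$-invariant.

We use Mautner's argument. For $\ga\in\Ga$ and $Z\in\g^{<1}(\ga)$, we have
$$\|\pi(\exp Z)\xi-\xi\|=\|\pi(\exp\ga^kZ)\xi-\xi\|\to0\qquad(k\to+\infty).$$
So the Lie algebra of the closed stabilizer of $\xi$ in $G$ contains every $\g^{<1}(\ga)$. By Lemma~\ref{Lem-Span}, it equals $\g$, and $G$ is connected.

\step{Fourth} The representation $\pi|_G$ has almost invariant vectors.

Let $\Omega\subset G$ be compact and $\varepsilon>0$. As $\xi\in\E_c$, there is $f\in C_c^\infty(G)$ with $\|\pi(f)\xi-\xi\|<\varepsilon$. Choose a finite set $\Omega'\subset G$ such that every $g\in\Omega$ satisfies $\|\delta_g*f-\delta_{g'}*f\|_1<\varepsilon$ for some $g'\in\Omega'$. By the third step, there is an index $n$ such that
$$\|\pi(f)\xi_n-\xi_n\|<\varepsilon\qquad\text{and}\qquad\max_{g'\in\Omega'}\|\pi(g')\xi_n-\xi_n\|<\varepsilon.$$
Then $\|\pi(g)\xi_n-\xi_n\|<4\varepsilon$ for all $g\in\Omega$. $\square$

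\subsection{Proof of Corollary~\ref{Cor-Hom}}
Let $\Ga$ act on $G$ by conjugation. Since $G$ has no compact factor, Furstenberg's proof of the Borel density theorem (\cite{Fu}, \cite[Section 3.2]{Zi}) shows that the Zariski dense subgroup $\Ga$ preserves no probability measure on $\PP(\g^*)$. A representation of $G$ gives a representation of $\Ga\ltimes G$ through the multiplication map. By Theorem~\ref{Theo-Lie}, it thus suffices to show that $G$ has no almost invariant vectors in $L^2_0(G/\Lambda;E)$.

Suppose that $(f_n)$ is such a sequence. The scalar functions $\varphi_n(x)=\|f_n(x)\|$ are almost invariant unit vectors in $L^2(G/\Lambda)$. The action of a Lie group on its quotient by a lattice has the spectral gap property \cite{BC}. Hence $\varphi_n\to1$ in $L^2$.

Let $\mu$ be the invariant probability measure on $G/\Lambda$. Choose a compact set $\widetilde B\subset G$ whose image $B$ in $G/\Lambda$ satisfies $\mu(B)>9/10$. As $G$ is unimodular, there is a constant $c$ such that
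$$\iint_{B\times B}\|f_n(x)-f_n(y)\|^2\,d\mu(x)\,d\mu(y)\leq c\int_{\widetilde B\widetilde B^{-1}}\|f_n\circ g-f_n\|^2\,dg,$$
and the right-hand side tends to $0$. On the complement of $B\times B$, which has measure less than $1/5$, the integrand is at most $2\varphi_n(x)^2+2\varphi_n(y)^2$. Therefore
$$\limsup_n\iint\|f_n(x)-f_n(y)\|^2\,d\mu(x)\,d\mu(y)\leq4/5.$$
But $f_n$ has integral zero, so Jensen's inequality shows that this double integral is at least $\|f_n\|^2=1$. This is a contradiction. $\square$

\end{document}
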